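# Unknot diagrams that need arbitrarily many extra crossings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct unknot diagrams with $n$ crossings that cannot be untangled by Reidemeister moves without passing through a diagram with $n+\Omega(\sqrt n)$ crossings. This proves the folklore conjecture that the number of extra crossings needed to untangle the unknot is unbounded. The best lower bound previously established was three. The same growth holds for every link type and for every finite set of local moves. The proof is elementary and uses no computation.

## 1. Introduction

Diagrams lie on the sphere $S^2$, so our lower bounds also hold in the plane. Write $\operatorname{cr}(D)$ for the number of crossings of $D$. For an unknot diagram $D$, let $m(D)$ be the least $m$ such that Reidemeister moves take $D$ to the round circle through diagrams with at most $\operatorname{cr}(D)+m$ crossings.

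### Previous results

Diagrams with $m(D)>0$ go back to Goeritz [7]. It is a folklore conjecture that $m$ is unbounded; see Burton et al. [2, Question 1] and Lunel, de Mesmay and Spreer [12, Conjecture 1.1].

- The best lower bound we know of is $m(D)\ge3$, proved for three diagrams by exhaustive computer search [2]. Kauffman and Lambropoulou [10] claimed superlinear growth, but [2] explains that this claim was not proved.
- Many more hard diagrams were found by Applebaum et al. [1] and by He and Lunel [9]. Their hardness is also certified by exhaustive search. The diagrams of Hass and Nowik [8] need quadratically many moves but no extra crossings.
- Lunel, de Mesmay and Spreer [12] proved that *splitting* certain three-component links needs $\Omega(\sqrt n)$ extra crossings. Their proof relies on two components being large torus knots, so it does not apply to unknots or unlinks. The lack of a corresponding family of unlink diagrams is noted in [4].
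- The best upper bound is $m(D)=O(\operatorname{cr}(D)^2)$, due to Dynnikov [5]; see also Lackenby [11].

### New results

**Theorem 1.** *For every $r\ge1$ there is an explicit unknot diagram $D_r$ with $n=288r^2$ crossings such that every sequence of Reidemeister moves from $D_r$ to a diagram with fewer than $n$ crossings contains a diagram with at least $n+r/4-2$ crossings. In particular,*
$$m(D_r)\ge \sqrt n/68-2 .$$
*The order of growth is exact for this family: $m(D_r)=\Theta(\sqrt n)$.*

**Corollary 2.** *Every link, and in particular every unlink, has diagrams with arbitrarily many crossings $N$ that cannot be brought to a minimal diagram without $\Omega(\sqrt N)$ extra crossings.*

A *local move* replaces a fixed tangle diagram in a disc by another fixed diagram of the same tangle, up to isotopy fixing the boundary.

**Corollary 3.** *For every finite set of local moves, untangling $D_r$ with these moves needs $r/4-O(1)$ extra crossings. So no finite set of local moves untangles all unknot diagrams monotonically, or with a bounded number of extra crossings.*

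Whether $m(D)$ can grow linearly or faster remains open.

### Method

Chang and Erickson [3] bound the *number* of local moves needed to simplify a plane curve. They evaluate a signed count of pairs of crossings, the defect, on curves made of many strands. To analyse this count they cut the curve along an auxiliary curve. They observe that the signed number of crossings between any two pieces is conserved by deformations that do not cross the auxiliary curve [3, §5.2].

We use a similar conservation law, with knot-theoretic signs, to bound the *size* of the intermediate diagrams. Our diagrams consist of $r$ parallel strands. We choose auxiliary arcs, called guides, for which the conserved counts account for all $n$ crossings.

An arbitrary sequence of moves will not avoid a fixed guide. However, while there are few extra crossings, some strand has none. We show that the guide can be redrawn beside such a strand without changing any of the counts. The guides can therefore be moved out of the way before every move.

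Doubling strands to make unknots hard goes back to Freedman, He and Wang [6], and is also used in [2, 9].

**Conventions.** All curves are immersed and in general position. Points and subarcs of a curve are understood in its parametrisation, while "meets" and "misses" refer to images. The *direction* of a crossing of an oriented arc $H$ with an oriented arc $V$ records whether $V$ crosses $H$ from the left or from the right. Its *sign* is the usual knot-theoretic sign.

## 2. The diagrams

A *long diagram* $T$ is a diagram of one oriented proper arc in an oriented disc. Suppose it has $c$ crossings. The arc makes $2c$ *passages* through crossings, numbered $1,\dots,2c$. Let $\bar k$ be the other passage through the same crossing as passage $k$.

The passages cut $T$ into *edges* $e_0,\dots,e_{2c}$. The edges $e_0,e_{2c}$ are the *tails*, and the union of the others is the *core*. Two faces are *outer*: each has one side on the boundary of the disc, between the two tails. The other faces are *inner*.

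Call $T$ **admissible** if $c\ge5$ and the following hold.

- **(A1)** Each inner face has two sides or at least four. Each outer face has at least five, counting the boundary side.
- **(A2)** The two crossings of each bigon have the same sign, and no crossing lies on two bigons.
- **(A3)** The four faces at each crossing are distinct. So are the five faces at each bigon: the bigon itself, the two faces across its sides, and the two faces opposite its corners.

The sign condition says that each bigon is alternating, so it does not depend on orientations. By (A1) no edge is a loop, since a loop would bound a monogon. Also the two tails end at different crossings, since otherwise an outer face would have three sides.

Let $T^r$ be the diagram made of $r$ parallel copies of $T$, in which each crossing becomes an $r\times r$ grid. Mark $2r$ points on the equator of $S^2$, labelled cyclically by $\mathbb Z/2r$. Put one copy of $T^r$ in the northern hemisphere, with its arcs joining $i$ to $1-i$. Put another in the southern hemisphere, with its arcs joining $i$ to $3-i$. Both placements preserve orientation. Thus the two copies are glued with an offset of one notch. Call the result $D(T,r)$. It has $2cr^2$ crossings.

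**Lemma 4.** *If $T$ is unknotted and has writhe zero, then $D(T,r)$ is an unknot diagram of writhe zero.*

*Proof.* The band along $T$ is unknotted and untwisted. So $T^r$ is isotopic, fixing the boundary, to $r$ parallel arcs without crossings. After this isotopy in both hemispheres there are no crossings. There is one component, because the two involutions compose to $i\mapsto i+2$ and each exchanges even and odd labels.

Orient the knot. If the copies in a hemisphere have orientations $\epsilon_1,\dots,\epsilon_r=\pm1$ relative to $T$, they contribute $(\sum\epsilon_i)^2\operatorname{writhe}(T)=0$ to the writhe. ∎

**Lemma 5.** *There is an admissible, unknotted long diagram of writhe zero with $144$ crossings.*

*Proof.* Start with the standard pretzel diagram $P(3,1,-4,-1)$, a diagram of Goeritz's type (compare [10]). A flype brings the two single crossings together, and they cancel. What remains is $P(3,-4)$, a closed two-strand braid with one net half-twist. So this is an unknot diagram. Its faces are five alternating bigons inside the columns, four faces with $4,5,5,4$ sides between the columns, and two more quadrilaterals.

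Cut it open along an edge and concatenate it with its mirror image. This gives an unknotted long diagram $T_0$ with $18$ crossings and writhe zero. Each inner face is an alternating bigon or has at least four sides. Each outer face has at least two corners at crossings.

By Lemma 4, $D(T_0,2)$ is an unknot diagram with $144$ crossings and writhe zero. The faces of $T_0^2$ are a copy of each face of $T_0$, a rectangle along each edge, and a square at each crossing. The offset gluing joins each outer face in one hemisphere to one tail rectangle in the other. Each merged face has at least four corners, and no two faces of the same hemisphere merge. Hence every face of $D(T_0,2)$ is an alternating bigon or has at least four sides.

Each crossing lies on one square, two different rectangles, and one copy of a face of $T_0$. Only the last can be a bigon. Around a bigon lie the rectangles of two different edges and the squares of two different crossings. This gives (A2) and (A3).

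Finally, cut $D(T_0,2)$ open along an edge that is not on a bigon. The two outer faces then have at least six sides, so (A1) holds. ∎

From now on $T$ is this diagram, $c=144$, $D_r=D(T,r)$ and $n=2cr^2$. By Lemma 4, $D_r$ is an unknot diagram.

A **block** of $T$ is either the pair of crossings of a bigon, or a single crossing that lies on no bigon. The blocks partition the crossings. The passages through a block $b$ form two *branches* $\beta,\beta'$, each consisting of $|b|$ consecutive passages. For a bigon, a branch consists of the two ends of one side. Fix an order of the two branches of each block. Let $w(b)$ be the sum of the signs in $b$. By (A2),
$$|w(b)|=|b|. \tag{1}$$

## 3. Arcs that follow a guide

A **guide** in an oriented disc is an oriented proper arc $\Gamma$ whose passages are paired as in $T$, with the same directions. It carries no over/under information. A connected plane graph is determined by its rotation system, so an orientation-preserving homeomorphism of discs takes $\Gamma$ to the underlying arc of $T$. We use the same names for its edges, faces and blocks.

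An oriented proper arc $A$ **follows $\Gamma$ on the left** if it meets $\Gamma$ as a left parallel copy would. Precisely:

- $A$ meets $\Gamma$ in exactly $2c$ points;
- the $k$-th point lies on the edge that leaves passage $k$ to the left;
- at this point $A$ passes from the face left of $e_{k-1}$ to the face left of $e_k$.

Following on the right is defined symmetrically, and **follows** means either. The arc $A$ may cross itself and other such arcs arbitrarily.

We say that the $k$-th point is *attached* to the crossing of passage $k$. This crossing is one end of the edge containing the point. The first and last points lie on the core of $\Gamma$.

The $2c$ points cut $A$ into **chords** $A[0],\dots,A[2c]$. The chord $A[k]$ has *type* $e_k$. It lies in a face that has $e_k$ as a side, and it joins the two sides adjacent to $e_k$. In a bigon, both its ends lie on the other side. We call $A[0]$ and $A[2c]$ the *end chords*, and the rest of $A$ its *body*.

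Two chords are **neighbours** if they lie in the same face and their types are two consecutive sides of that face. A crossing between neighbours is **essential**. Since the tails end at different crossings,
$$\text{two end chords are never neighbours.} \tag{2}$$

The types of two neighbours meet at a corner of their face. This corner belongs to a block $b$, and there one type ends at a passage of $\beta$ and the other at a passage of $\beta'$. In a bigon, both corners give the same assignment.

Let $A,B$ follow $\Gamma$, possibly with $A=B$. Define
$$X_b(A,B)=X_b^\Gamma(A,B)$$
to be the set of essential crossings with block $b$ whose $\beta$-chord belongs to $A$ and whose $\beta'$-chord belongs to $B$. For any family of arcs following $\Gamma$, these sets partition the essential crossings.

For a branch $\beta=\{j,\dots,k\}$, put $A^\beta=A[j-1]\cup\dots\cup A[k]$.

**Lemma 6.** *Let $A,B$ follow $\Gamma$, and let $b$ be a block.*

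*(a) $X_b(A,B)$ is the set of all crossings between $A^\beta$ and $B^{\beta'}$.*

*(b) Let $u\in b$ have passages $k\in\beta$ and $\bar k\in\beta'$. Exactly one face at $u$ contains both one of $A[k-1],A[k]$ and one of $B[\bar k-1],B[\bar k]$. Call these two chords the pair at $u$. Then $X_b(A,B)$ consists of the crossings between the two chords of the pair at $u$, as $u$ ranges over $b$.*

*(c) If this face is not a bigon, the chords of the pair have interleaved ends on four different sides, so they cross an odd number of times. The two crossings of a bigon have the same pair exactly when that pair lies in the bigon.*

*Proof.* Consider the local picture of a crossing or of a bigon. If an edge incident to $\beta$ and an edge incident to $\beta'$ border the same region, they are consecutive at a corner in $b$. By (A3), different regions of the picture are different faces. This gives (a).

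The chords $A[k-1],A[k]$ lie in the two quadrants at $u$ on one side of passage $k$. The two chords of $B$ lie in the two quadrants on one side of passage $\bar k$. Exactly one quadrant is common, which gives (b).

If the face has at least four sides and the types are $e,f$, write the consecutive sides as $e^-,e,f,f^+$. One chord joins $e^-$ to $f$, and the other joins $e$ to $f^+$. Finally, a pair shared by both crossings of a bigon has the two sides of the bigon as its types, so it lies in the bigon. The converse is clear. ∎

## 4. Changing the guide

Let $\mathcal A$ be a finite family of arcs following $\Gamma$, and let $S$ be one more such arc. Call $S$ **taut** if every crossing of $S$ with itself or with an arc of $\mathcal A$ is essential, and
$$|X_b(S,A)|=|X_b(A,S)|=|b|\qquad\text{for all blocks }b\text{ and all }A\in\mathcal A\cup\{S\}.$$
Thus each chord of $S$ is simple and misses every other chord that is not its neighbour. Nothing is assumed about crossings within $\mathcal A$.

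**Lemma 7.** *If $S$ is taut, then $S$ is a guide, every arc of $\mathcal A$ follows $S$, and*
$$X_b^S(A,B)=X_b^\Gamma(A,B)\qquad\text{for all blocks }b\text{ and all }A,B\in\mathcal A.$$

*Proof.* Chords are taken with respect to $\Gamma$. Let $A$ be any arc of $\mathcal A$.

**Step 1: naming the crossings.** Let $H,V\in\{\Gamma,S,A\}$, not both $A$. We name the points at which $H$ crosses $V$ as $x_k(H,V)\in H$, for $1\le k\le 2c$. The points $x_k(H,V)$ and $x_{\bar k}(V,H)$ will be the same crossing, and its direction will be that of passage $k$ with passage $\bar k$ in $T$.

Let $x_k(\Gamma,\Gamma)$ be passage $k$. For $H\ne\Gamma$, let $x_k(H,\Gamma)$ be the $k$-th intersection with $\Gamma$. This also defines $x_k(\Gamma,H)$.

In the remaining cases one of $H,V$ is $S$. Take the pair of Lemma 6 with $H$ at passage $k$ and $V$ at passage $\bar k$.

- If the pair is not in a bigon, tautness and Lemma 6(c) show that its chords cross exactly once. Call this point $x_k(H,V)$. The cyclic order of the four ends forces the stated direction.
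- If the pair is in a bigon, its chords cross exactly twice. Their ends do not interleave, so the two directions are opposite. The same is true of the two corners of the bigon. Name the two points by matching directions.

In particular,
$$x_k(H,V)\in H[k-1]\cup H[k]\qquad\text{for }H\ne\Gamma. \tag{3}$$
Let $x_0(H,V)$ and $x_{2c+1}(H,V)$ denote the endpoints of $H$.

**Step 2: order along an edge.** *Let $e$ be an edge of $\Gamma$ joining crossings $u$ and $v$. Let $p\in V$ and $p'\in V'$ be points on $e$ attached to $u$ and $v$ respectively, where $V,V'\in\{S,A\}$ are not both $A$. Then the order along $e$ is $u,p,p',v$.*

Let $F$ be a face at $e$ with at least four sides. Write its sides as
$$\dots,f_{-2},\ f_{-1},\ e,\ f_1,\ f_2,\dots,$$
with $f_{-1}$ at $u$ and $f_1$ at $v$. The chord $P$ in $F$ ending at $p$ has type $f_{-1}$, and its other end is on $f_{-2}$. The chord $P'$ ending at $p'$ has type $f_1$, and its other end is on $f_2$. These chords are not neighbours, and one belongs to $S$. So they are disjoint.

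If $F$ has at least five sides, then $f_{-2}\ne f_2$, and disjointness forces the claimed order. If $F$ has four sides, the other ends of $P$ and $P'$ are attached to the two ends of the opposite edge. By disjointness, they are in the claimed order exactly when $p,p'$ are.

Now start at $e$ and cross quadrilaterals from side to opposite side, in both directions. This traces out a ladder. Each rail goes straight through every crossing it meets, so it runs monotonically along the arc $\Gamma$. The ladder therefore ends in both directions.

It cannot end at bigons in both directions. If it did, the two rails and the far sides of the two bigons would form a closed component of $\Gamma$. So one end is a face with at least five sides. The order is correct there, and hence on $e$.

**Step 3: order along every arc.** *Let $H,V,V'\in\{\Gamma,S,A\}$, with at most one of the three equal to $A$. Then, for $1\le k<2c$,*
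$$x_k(H,V)\ \text{ precedes }\ x_{k+1}(H,V')\ \text{ along }H. \tag{4}$$

For $H=\Gamma$, this is immediate unless both points are interior to $e_k$, and then it is Step 2.

Let $H\ne\Gamma$. By (3), we may assume that both points are interior to $Q=H[k]$. Then $V,V'\ne\Gamma$. Let $F$ be the face containing $Q$, and let $e=e_k$ run from $u$ to $v$.

*Suppose $F$ has at least four sides.* In the notation of Step 2, the two points are the unique crossings of $Q$ with chords $P\subset V$ and $P'\subset V'$ of types $f_{-1}$ and $f_1$. Choose a simple arc in the image of $P$ joining its ends. By Step 2, and since $P$ misses $P'$, this arc separates $f_{-1}$ from $P'$. As $Q$ starts on $f_{-1}$, it meets $P$ first.

*Suppose $F$ is a bigon*, with sides $e$ and $f$. Traverse each chord in $F$ from its $u$-end (the end attached to $u$) to its $v$-end.

A chord $R$ of $S$ in $F$ is simple, and its ends are in the correct order by Step 2. So it cuts off a half-disc, its *cap*, exactly as a true parallel copy would. A chord of the other type crosses $R$ twice, first entering the cap and then leaving it. Comparing directions gives:

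> $(*)$ Along any neighbour of a chord $R\subset S$ in $F$, the crossing with $R$ named after $u$ precedes the one named after $v$.

This proves (4) when $V=V'=S$.

Otherwise $H=S$, and there are disjoint chords $P_S\subset S$ and $P_A\subset A$ of type $f$ in $F$. Let $s_u,s_v$ and $a_u,a_v$ be their crossings with $Q$. We need $a_u<s_v$ and $s_u<a_v$ along $Q$. By $(*)$, $s_u$ precedes $s_v$ along both $Q$ and $P_S$.

If $P_A$ lies in the cap of $P_S$, then $a_u$ and $a_v$ both lie between $s_u$ and $s_v$, and we are done.

If not, Step 2 shows that the $u$-end of $P_A$ lies before both ends of $P_S$ on $e$, and its $v$-end lies after both. The initial parts of $Q$ and $P_S$, up to $s_u$, cut off a region at the corner $u$. Their final parts, from $s_v$, cut off a disjoint region at $v$. The chord $P_A$ starts in the first region, ends in the second, and misses $P_S$. So its first crossing with $Q$ is before $s_u$, and its last is after $s_v$. By $(*)$, these crossings are $a_u$ and $a_v$ respectively. This proves (4).

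**Step 4: $S$ is a guide, and $A$ and $\Gamma$ follow it.** By (4), the points $x_k(S,S)$ occur in order along $S$. They are paired as in $T$, with the same directions. So $S$ is a guide.

Let $H\in\{A,\Gamma\}$. By (4), the points $x_k(H,S)$ occur in order along $H$. Also by (4), the crossing $x_k(H,S)$ lies on $S$ between passages $\bar k-1$ and $\bar k+1$. So it lies on the edge of $S$ leaving passage $k$ to the left or on the one leaving to the right. It has the required direction.

Between two consecutive such points, $H$ stays in one face of $S$. The faces on the two sides of an edge are different. Hence the choice of left or right is the same for all $k$, and $H$ follows $S$.

**Step 5: $X_b^\Gamma(A,B)\subseteq X_b^S(A,B)$.** Let $y\in X_b^\Gamma(A,B)$ lie on chords $P\subset A$ and $Q\subset B$ in a face $F$. Write $\beta=\{j,\dots,k\}$. By Lemma 6(a) for the guide $S$, it suffices to show that $y$ lies on $A$ between $x_{j-1}(A,S)$ and $x_{k+1}(A,S)$, and similarly on $B$. These four inequalities are symmetric. We show that $y$ precedes $x_{k+1}(A,S)$.

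By (3), the only case to check is that $k<2c$, $P=A[k]$, and $x_{k+1}(A,S)$ is a crossing of $P$ with a chord $P'$ of $S$. Since $k+1\notin\beta$, the edge $e_k$ is not on a bigon. So $F$ has at least four sides.

In the notation of Step 2 with $e=e_k$, the chords $Q$ and $P'$ have types $f_{-1}$ and $f_1$. They are disjoint, and by Step 2 the end of $Q$ on $e$ precedes that of $P'$. So the simple arc $P'$ separates $Q$ from $f_1$. The chord $P$ crosses $P'$ exactly once and ends on $f_1$. Hence $y$ comes before that crossing.

**Step 6: the reverse inclusion.** Let $V\in\mathcal A\cup\{\Gamma\}$. By (4), the crossing $x_k(\Gamma,V)$ lies on $\Gamma$ between the points $x_{k\pm1}(\Gamma,S)$, and on $V$ between the points $x_{\bar k\pm1}(V,S)$.

Let $b$ be the block of passage $k$. By Lemma 6(a), this crossing belongs to $X_b^S(\Gamma,V)$ if $k\in\beta$, and to $X_b^S(V,\Gamma)$ if $k\in\beta'$. These are all the crossings of $\Gamma$ with $V$. So $\Gamma$ is taut with respect to the guide $S$ and the family $\mathcal A$. Now apply Steps 1–5 with $\Gamma$ and $S$ exchanged. ∎

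## 5. Frames

The lower bound in Theorem 1 is trivial for $r\le8$, so assume $r\ge9$. For $a\in\{1,2\}$ write $a^*=3-a$.

A **frame** for a knot diagram $E$ consists of two arcs $\Gamma_1,\Gamma_2$ in $S^2$, with cores $Z_1,Z_2$, and a decomposition of the parameter circle of $E$ into consecutive intervals
$$B_1,C_1,B_2,C_2,\dots,B_{2r},C_{2r}.$$
For $i\equiv a\pmod 2$, call $A_i=C_{i-1}B_iC_i$ an *$a$-strand* and $B_i$ an *$a$-body*. We require the following for $a=1,2$.

- **(F1)** The cores are disjoint. Let $U_a$ be the component of $S^2\setminus Z_{a^*}$ containing $Z_a$, completed to a closed disc by cutting along $Z_{a^*}$. Then $\Gamma_a$ is a guide in $U_a$.
- **(F2)** Each $a$-strand $A_i$, suitably oriented, is a proper arc in $U_a$ that follows $\Gamma_a$ and has body $B_i$.
- **(F3)** For all $a$-strands $A,A'$, possibly equal, and all blocks $b$,
$$\sum_{y\in X_b^{\Gamma_a}(A,A')}\operatorname{sign}(y)=w(b).$$

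The signs in (F3) use the orientations from (F2), which need not come from one orientation of the knot. Call the crossings in these sets *$a$-essential*.

**Lemma 8.** *A diagram with a frame has at least $n$ crossings. The diagram $D_r$ has a frame.*

*Proof.* By (2), every $a$-essential crossing involves an $a$-body. An $a$-body is not part of any $a^*$-strand. So no crossing is both $1$-essential and $2$-essential, and all the sets in (F3) are disjoint. By (1), each has at least $|b|$ elements. Their total size is at least $2r^2\sum_b|b|=n$.

In $D_r$, choose one copy of $T$ in each hemisphere, so that the two are not consecutive along the knot. Draw a close parallel $\Gamma_a$ of each. Within its hemisphere, all $r$ copies follow $\Gamma_a$. Their bodies define the $B_i$, and the intervals between them are the $C_i$.

By Lemma 6(a), $X_b(A,A')$ consists of one copy of each crossing of $b$, and all crossings arise in this way. So (F3) holds. By (2), the $C_i$ are simple and pairwise disjoint. Prolong both ends of $\Gamma_a$ beside the adjacent $C_i$ until they reach $Z_{a^*}$. This creates no intersection of $\Gamma_a$ with itself or with an $a$-strand. So (F1) and (F2) hold. ∎

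**Proposition 9.** *Suppose $E$ has a frame and $\operatorname{cr}(E)<n+r/4-2$. Then every diagram obtained from $E$ by one Reidemeister move has a frame.*

*Proof.* The move takes place in a closed disc $\Delta$. This disc meets $E$ in at most three arcs, each passing through crossings at most twice. We first build a new frame for $E$ whose guides miss $\Delta$.

**Step 1: choosing two strands.** Mark $|b|$ crossings in each set in (F3). Call all unmarked crossings of $E$ *surplus*. There are $s=\operatorname{cr}(E)-n$ of them, and $r>4s+8$.

Consider the intervals
$$R_i=B_{i-1}C_{i-1}B_iC_iB_{i+1}.$$
Call $i$ *good* if $R_i$ misses $\Delta$ and passes through no surplus crossing.

A parameter value lies in at most two $R_i$ of each parity. So the surplus crossings spoil at most $4s$ indices of each parity.

Since $c\ge5$, some block contains neither the first nor the last crossing of $T$. Applying (F3) to this block shows that every body passes through at least $r$ crossings. So no arc of $E$ in $\Delta$ contains a body. Each such arc therefore lies in some $B_jC_jB_{j+1}$, and spoils at most two indices of each parity.

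Thus at least $r-4s-6\ge3$ indices of each parity are good. Choose a good odd index $i_1$ and a good even index $i_2\ne i_1\pm1$. Then $R_{i_1}$ and $R_{i_2}$ are disjoint parameter intervals.

Draw a parallel copy of each $R_{i_a}$. Make the copies so close that they miss $\Delta$, and that their crossings are just the copies of the crossings of the $R_{i_a}$. Let $S_a$ be the part running beside $A_{i_a}$. It is a proper arc in $U_a$ that follows $\Gamma_a$.

Every crossing of $A_{i_a}$ with an $a$-strand is marked. It is $a$-essential, because it involves no $a^*$-body. Hence the sets $X_b(A_{i_a},A)$ and $X_b(A,A_{i_a})$ have exactly $|b|$ elements, for every $a$-strand $A$. The parallel copy inherits these properties. In particular, each element of $X_b(A_{i_a},A_{i_a})$ gives one element in each of $X_b(S_a,S_a)$, $X_b(S_a,A_{i_a})$ and $X_b(A_{i_a},S_a)$.

So $S_a$ is taut for the family of $a$-strands. By Lemma 7, it is a guide that they all follow, with the same sets $X_b$. Let $Z_a'$ be its core. Since the cores have changed, we must adjust the ends of the strands and guides.

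**Step 2: the changes on the two sides are separated.** Let $Y_a$ be the union of $Z_a$ and the body of $S_a$ with respect to $\Gamma_a$. This set is connected.

A crossing between a $1$-body and a $2$-body is surplus, so $B_{i_a}$ misses all $a^*$-bodies. It follows that $Y_1\cap Y_2=\emptyset$ and that all $a^*$-bodies miss $Y_a$.

Let $N_a$ be the complement of the component of $S^2\setminus Y_a$ that contains $Y_{a^*}$. Any connected set that meets $Y_a$ and misses $Y_{a^*}$ also misses $N_{a^*}$. This applies to $N_a$ and to every $a$-body. In particular $N_1\cap N_2=\emptyset$.

Let $A$ be an $a$-strand or $S_a$. Its *new body* is the subarc from $x_1(A,S_a)$ to $x_{2c}(A,S_a)$, in the notation of Lemma 7. At each end, the old and new bodies differ by a subarc. Call this subarc a *gain* if it lies in the new body, and a *loss* if it lies in the old one.

We claim that all these gains and losses lie in $N_a$, and that the losses lie in inner faces of $\Gamma_a$. By symmetry, consider the initial end of $A$. By (3), there are two cases.

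- *The point $x_1(A,S_a)$ lies on $A[1]$.* Then the subarc is a loss, in a face adjacent to $e_1$. The outer faces are the two faces adjacent to $e_0$, so by (A3) this face is inner. It is separated from $Z_{a^*}$ by $Z_a$, so it lies in $N_a$.

- *The point $x_1(A,S_a)$ lies on $A[0]$.* Then the subarc is a gain. Put $l=\bar1$. By Lemma 6(b), the chords $S_a[l-1]$ and $S_a[l]$ lie in the two outer faces and join on $e_0$. Their union $g$ is a simple arc in the body of $S_a$. By (A1), both its ends lie on $Z_a$. Close $g$ by a path in $Z_a$ to a Jordan curve in $Y_a$. The chord $A[0]$ starts on $Z_{a^*}$, and its interior crosses this curve exactly once, at $x_1(A,S_a)$. So the rest of $A[0]$ lies in $N_a$.

This proves the claim. Consequently,
$$Z_a'\subset N_a,\qquad\text{and all old and new $a$-bodies miss }N_{a^*}. \tag{5}$$

**Step 3: the new frame.** Gains at opposite ends of an interval $C_i$ lie in the disjoint sets $N_1$ and $N_2$. So the new bodies $B_i'$ are disjoint parameter intervals, in the same cyclic order as before. They define new intervals $C_i'$ and new strands $A_i'$.

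A new $a$-strand arises from the old one by deleting an $a^*$-gain or appending an $a^*$-loss at each end. Let $\Gamma_a'$ be the part of our parallel copy that runs beside $A_{i_a}'$. It arises from $S_a$ in the same way. Its deleted and appended pieces lie in the same regions as those of $A_{i_a}$. All these changes take place in $N_{a^*}$.

By (5), $E$ meets $Z'_{a^*}$ only on the old $a^*$-strands. These intersections are among the points $x_k(A,S_{a^*})$, so they lie in the new $a^*$-bodies. Hence each new $a$-strand meets $Z'_{a^*}$ exactly in its endpoints, and so does $\Gamma_a'$.

We check that $\Gamma_a'$ has the same self-crossings as $S_a$, and the same intersections with the $a$-strands. None is deleted, because by (5) they all lie outside $N_{a^*}$.

Suppose one is created. Appended pieces lie in inner faces of $\Gamma_{a^*}$, which $S_a$ and the old $a$-strands do not enter. So the new intersection is between appended pieces. It is therefore a copy of a crossing $y$ of $E$ both of whose passages lie on $a^*$-losses, at least one of them in $R_{i_a}$.

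Since $i_a$ is good, $y$ is marked, and so it is $a^*$-essential. By Lemma 7 it is also essential with respect to $S_{a^*}$. But with respect to $S_{a^*}$, losses lie on end chords. This contradicts (2).

Thus $\Gamma_a'$ has core $Z_a'$, and the two new cores are disjoint by (5). Moreover $\Gamma_a'$ is a guide in the new disc, and the new $a$-strands follow it with bodies $B_i'$. This gives (F1) and (F2).

An essential crossing with respect to $S_a$ or $\Gamma_a'$ involves a new $a$-body. So it lies outside $N_{a^*}$, where nothing has changed. Therefore, for all $a$-strands $A_i,A_j$,
$$X_b^{\Gamma_a'}(A_i',A_j')=X_b^{S_a}(A_i,A_j)=X_b^{\Gamma_a}(A_i,A_j).$$
The orientations are unchanged, so (F3) holds.

**Step 4: the move.** The new guides miss $\Delta$. Perform the move, keeping the guides and the decomposition. Conditions (F1) and (F2) are unaffected. Each arc of a strand in $\Delta$ lies in a single chord.

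- A move of type I creates or removes a self-crossing of a chord. Such a crossing is not essential.
- A move of type II creates or removes two crossings of opposite signs between the same two arcs. They lie in the same set in (F3), or in none.
- A move of type III preserves the sign of each crossing and the pair of arcs that form it.

So (F3) still holds. ∎

## 6. Proofs of the main results

**Proof of Theorem 1.** Consider a sequence of Reidemeister moves starting at $D_r$ in which every diagram has fewer than $n+r/4-2$ crossings. Isotopies of the sphere carry frames along. By Lemma 8 and Proposition 9, every diagram in the sequence has a frame, and so has at least $n$ crossings. This proves the lower bound. Also $r/4=\sqrt{n/288}/4\ge\sqrt n/68$.

For the upper bound, regard $T^2$ as a tangle in a ball. Its two arcs are the edges of an unknotted, untwisted band. This band lies in a properly embedded disc bounded by the equator of the ball. Slide one arc across this disc, away from the other, until it lies next to the equator. In general position, this gives a fixed sequence of Reidemeister moves in which one copy of $T$ stays still and the other loses all its crossings.

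Replace the stationary copy by $j-1$ close parallel copies. We obtain a sequence from $T^j$ to $T^{j-1}$ together with a crossing-free arc. Throughout it, the moving arc has at most $Cj$ crossings, for a constant $C$ depending only on $T$. Doing this for $j=r,\dots,1$ in each hemisphere untangles $D_r$ with at most $Cr$ extra crossings. ∎

**Proof of Corollary 2.** Fix a diagram $L$ of the link, with $k$ crossings, and choose a component $K$. Form the connected sum of $D_r$ with a tiny copy of $L$ along $K$, away from the guides. The result is a diagram of the same link with $N=n+k$ crossings.

Deleting the other components leaves a knot diagram with a frame, since we have only added self-crossings to one chord. A Reidemeister move on the link induces a Reidemeister move or an isotopy on this component. By Lemma 8 and Proposition 9, any sequence that reaches fewer than $n$ crossings passes through a diagram with at least $N+r/4-2-k$ crossings. For large $r$, minimal diagrams have at most $k<n$ crossings. ∎

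**Proof of Corollary 3.** By Reidemeister's theorem for tangles, each local move is a fixed finite sequence of Reidemeister moves inside its disc. So there is a constant $K$ such that every move in the finite set can be performed with at most $K$ extra crossings. An untangling of $D_r$ by these moves with $m$ extra crossings therefore gives $m+K\ge r/4-2$. ∎
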